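\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qb}{{\overline{\mathbb Q}}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\bE}{\mathbf E}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\per}{\operatorname{per}}
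\renewcommand{\Im}{\operatorname{Im}}

\title{Higher tame kernels of infinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bass and Tate proved that the tame kernel in the Milnor $K$-theory of a global field is finitely generated in every degree. We show that their theorem does not extend to finitely generated fields: there is a smooth projective threefold over $\Z[1/N]$ whose unramified Milnor $K_4$ has infinite rank. In particular, the $K$-cohomology of a regular scheme of finite type over $\Z$ need not be finitely generated. Unless Bass's conjecture on Quillen's $K$-groups is false, infinite rank cannot occur for tame kernels of lower degree. In degrees $5\leq n\leq d+1,$ it occurs for all sufficiently small models of any finitely generated field of transcendence degree $d\geq4$ over $\Q.$
\end{abstract}

\maketitle

\section{Introduction}\label{section: introduction}

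Let $F$ be a finitely generated field and let $\cX$ be a regular model of $F,$ that is, a regular integral scheme of finite type over $\Z$ with function field $F.$ Every point $x\in\cX^{(1)}$ of codimension one defines a tame symbol $\partial_x$ on the Milnor $K$-groups of $F.$ The $n$-th \emph{tame kernel}, or unramified Milnor $K$-group, of $\cX$ is
\[T_n(\cX):=\ker\Big\{K_n^M(F)\xrightarrow{(\partial_x)}\bigoplus_{x\in\cX^{(1)}}K_{n-1}^M(k(x))\Big\}.\]

The group $T_1(\cX)$ is the unit group of $\cX,$ which is finitely generated. If $\dim\cX=1,$ then $T_n(\cX)$ is finitely generated for all $n$ by a theorem of Bass and Tate (\cite[Chapter II]{Bass-Tate}). If $\cX$ is a proper arithmetic surface, $T_2(\cX)$ is the group that appears in Beilinson's conjecture on $K_2$ of curves (see \cite[Section 3]{DdJZ}).

We consider the problem whether the theorem of Bass and Tate holds in all dimensions. This is the counterpart for Milnor $K$-theory of Bass's conjecture (\cite{Bass}) that Quillen's groups $K_n(\cX)$ are finitely generated. It also bears on the finite generation of $K$-cohomology, by which we mean the $E_2$-terms of the coniveau spectral sequence converging to $K_*(\cX),$ because $T_n(\cX)_\Q$ is a direct summand of $E_2^{0,-n}\otimes\Q.$ To our knowledge, both problems were open. We answer them in the negative.

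\begin{thm}[Theorem~\ref{thm: main} and Corollary~\ref{cor: projective}]\label{thm: intro 1}
Let $E$ be the elliptic curve
\begin{equation}\label{eq: Tate form}
y^2+(1-t)xy-(t+t^2)y=x^3-(t+t^2)x^2
\end{equation}
over $\Q(t),$ and let $F$ be the function field of $E\times_{\Q(t)}E.$ There is a model $\overline\cX$ of $F,$ smooth and projective over $\Z[1/N]$ for some $N,$ such that $T_4(\overline\cX)$ has infinite rank.
\end{thm}

In higher transcendence degree, no special choice of field is needed.

\begin{thm}[Corollary~\ref{cor: all fields}]\label{thm: intro 2}
Let $F$ be a finitely generated field of transcendence degree $d\geq4$ over $\Q.$ Every regular model of $F$ has a dense open subscheme $\mathcal U$ such that $T_n(\mathcal U)$ has infinite rank for $5\leq n\leq d+1.$
\end{thm}

These theorems do not disprove Bass's conjecture itself. Our elements of $T_4$ are linearly independent modulo the image of $K_4,$ so they support a differential of infinite rank in the coniveau spectral sequence. For $n\leq3$ there is no such differential, and Bass's conjecture implies that $T_n(\cX)$ has finite rank (Proposition~\ref{prop: low degree}). At the other end, Bass and Tate ask whether $K_n^M(F)$ is torsion for $n>d+1.$

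The closest earlier result is Schoen's theorem (\cite{Schoen}) that complex multiplication cycles span a group of infinite rank modulo algebraic equivalence on an elliptic modular threefold over $\Qb.$ These cycles $z$ are defined over larger and larger number fields, so they contradict no finiteness statement over $\Q.$ We multiply $z$ by a class $\beta$ in $K_3$ of its field of definition and take the trace. A linear relation in motivic cohomology among the traces of the products $z\cdot\beta$ gives an element of $T_4,$ which the regulator can detect.

The difficulty is to prove that such relations exist. They are predicted by Beilinson's conjectures, but finiteness is not known for the motivic cohomology group that contains these traces. We obtain $\beta$ by evaluating one of Beilinson's Eisenstein classes (\cite{Beilinson modular, Deninger}) on the cycle $z$ itself. Then $z\cdot\beta$ depends linearly on the square $z\times z.$ The sums of these squares come from the moduli space of elliptic curves with four additional marked points, whose Chow groups are finitely generated. Only the Eisenstein class depends on the level structure.

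Section~\ref{section: tame kernels} contains the general part of the argument, and Section~\ref{section: modular} the construction.

\medskip
{\it Convention.} Schemes are separated, and $\Qb$ is the algebraic closure of $\Q$ in $\C.$ For a regular scheme $V$ essentially of finite type over a field or over $\Z$ and a closed subset $Z,$ we write
\[H^i_Z(V,n):=K^Z_{2n-i}(V)^{(n)}_\Q\]
for rational motivic cohomology with supports. We use its standard properties (\cite{Soule, Cisinski-Deglise}): pullbacks, products, projective pushforwards, localization sequences, purity, continuity and their compatibilities. We have $H^{2n}(V,n)=CH^n(V)_\Q.$ For a field $k$ we have $H^n(k,n)=K_n^M(k)_\Q,$ and on these groups the boundary maps are the tame symbols up to sign. Cohomology of $V(\C)$ means singular cohomology.

\section{Tame kernels}\label{section: tame kernels}

We explain how elements of $T_4$ arise from families of surfaces and how to detect them. We begin with the reason for considering the degree $4.$

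\subsection{The case of low degree}

The following is well known (cf. \cite{EVMS} for varieties over a field).

\begin{prop}\label{prop: low degree}
Let $\cX$ be a regular model of a finitely generated field. The map $H^n(\cX,n)\longrightarrow T_n(\cX)_\Q$ is surjective for $n\leq3.$ For $n=4,$ its cokernel embeds in a subquotient of $\bigoplus_{x\in\cX^{(2)}}H^1(k(x),2).$
\end{prop}

\begin{proof}
In the coniveau spectral sequence
\[E_1^{p,q}=\bigoplus_{x\in\cX^{(p)}}H^{q-p}(k(x),n-p)\Longrightarrow H^{p+q}(\cX,n),\]
we have $E_2^{0,n}=T_n(\cX)_\Q.$ For $r\geq2,$ the differential $d_r$ maps $E_r^{0,n}$ to a subquotient of $\bigoplus_{x\in\cX^{(r)}}H^{n-2r+1}(k(x),n-r).$ This group vanishes if $n-r\leq1,$ because $H^i(k,m)=0$ for a field $k$ when $i<m\leq1.$
\end{proof}

We shall also use the following consequence of Milnor's exact sequence.

\begin{lemma}\label{lem: torus}
$T_n(\cX\times\Gm)\cong T_n(\cX)\oplus T_{n-1}(\cX).$
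\end{lemma}

\begin{proof}
By \cite[Theorem 2.3]{Milnor}, the elements of $K_n^M(F(u))$ that are unramified on $\mathbb G_{m,F}$ are exactly those of the form $a+\{u\}\cdot b,$ with unique $a\in K_n^M(F)$ and $b\in K_{n-1}^M(F).$ For $x\in\cX^{(1)},$ the tame symbol of this element along $x\times\Gm$ is $\partial_xa\pm\{u\}\cdot\partial_xb.$ It vanishes if and only if $\partial_xa$ and $\partial_xb$ both do.
\end{proof}

\subsection{Cycles homologous to zero on a divisor}\label{subsection: divisor}

In this subsection, $X$ is a smooth quasi-projective geometrically integral threefold over $\Q.$

\begin{defn}\label{defn: R}
Let $R(X)$ be the space of cycles of codimension two on $X_\Qb$ with rational coefficients whose class in $H^4_Z(X(\C),\Q)$ vanishes for some divisor $Z\subset X$ that is defined over $\Q$ and contains their support.
\end{defn}

The vanishing can be tested in $l$-adic cohomology, so $R(X)$ is stable under $\Gal(\Qb/\Q).$ This equivalence relation is the description of algebraic equivalence, up to torsion, given by Bloch and Ogus (\cite[Section 7]{Bloch-Ogus}). We only need the definition.

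Put $\mathcal H:=\varinjlim_UH^3(U(\C),\Q(2)),$ where $U$ runs over the dense open subschemes of $X,$ and let $M\subset\mathcal H$ be the image of $H^3(X(\C),\Z(2)).$ It is a free abelian group of finite rank. By comparison with \'etale cohomology, $\Gal(\Qb/\Q)$ acts on $\mathcal H\otimes\Q_l$ and preserves $M\otimes\Z_l.$ Hence it acts on $M\otimes\Q/\Z.$

Let $\omega$ be a holomorphic $3$-form on a smooth compactification $\overline X$ of $X.$ By duality, we identify $H^3(U(\C),\Q(2))$ with the third homology of $\overline X(\C)$ relative to the complement of $U(\C).$ Since $\omega$ is closed and vanishes on proper subvarieties, integration of $\omega$ defines a $\Q$-linear map
\[\per\colon\mathcal H\longrightarrow\C.\]

\begin{lemma}\label{lem: denominators}
Let $L\subset\Qb$ be a number field, and let $m\geq1$ be an integer that kills the $\Gal(\Qb/L)$-invariants of $M\otimes\Q/\Z.$ Let $c$ be an integral cycle of codimension two on $X_\Qb$ fixed by $\Gal(\Qb/L),$ and let $\delta\in H^3((X\setminus|c|)(\C),\Z(2))$ have boundary $c.$ If $c\in R(X),$ then $m\cdot\per(\delta)\in\per(M).$
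\end{lemma}

\begin{proof}
Choose $Z$ for $c$ as in Definition~\ref{defn: R}. The restriction of $\delta$ to $X\setminus Z$ has zero boundary in $H^4_Z(X(\C),\Q(2)).$ Thus the image $\bar\delta\in\mathcal H$ of $\delta$ lies in $M\otimes\Q.$

Let $\sigma\in\Gal(\Qb/L)$ and let $l$ be a prime. The class $\sigma\delta-\delta$ in the \'etale cohomology of $X_\Qb\setminus|c|$ with coefficients in $\Z_l(2)$ has boundary $\sigma c-c=0.$ So it extends to $X_\Qb,$ and $\sigma\bar\delta-\bar\delta\in M\otimes\Z_l.$ Therefore the class of $\bar\delta$ in $M\otimes\Q/\Z$ is invariant, and $m\bar\delta\in M.$
\end{proof}

\subsection{A criterion for non-vanishing}\label{subsection: criterion}

Let $\cY$ be a smooth affine curve over $\Z[1/N]$ with geometrically connected fibers. Let $\cX\longrightarrow\cY$ be a smooth projective morphism whose fibers are geometrically connected surfaces. We write $X\longrightarrow Y$ for its base change to $\Q$ and $F$ for the function field of $X.$ For a finite set $D$ of closed points of $Y,$ let $\cD$ be its closure in $\cY.$ A class $\theta\in H^4(\cX\setminus\cX_\cD,4)$ has a restriction $\theta_F\in K_4^M(F)_\Q$ and, for each $x\in D(\Qb),$ a residue in
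\[H^5_{X_x}(X_\Qb,4)\cong H^3(X_x,3).\]

Beilinson's regulator (\cite{Beilinson}) maps motivic cohomology to real Deligne-Beilinson cohomology. It is compatible with supports, products, pushforwards and cycle classes. For a point, it gives a homomorphism
\[r\colon H^1(\Qb,2)\longrightarrow\C/\R(2)\cong\R.\]

\begin{prop}\label{prop: criterion}
Let $\theta\in H^4(\cX\setminus\cX_\cD,4).$ Suppose that the residue of $\theta$ at each $x\in D(\Qb)$ is $z_x\cdot b_x,$ where $z_x$ is a divisor on the surface $X_x$ and $b_x\in H^1(\Qb,2).$ Then $\theta_F\in T_4(\cX)_\Q.$ If $\theta_F$ lies in the image of $H^4(X,4),$ then
\[\sum_{x\in D(\Qb)}r(b_x)\,z_x\in R(X)\otimes\R.\]
\end{prop}

\begin{proof}
The class $\theta_F$ is unramified at all points of codimension one outside $\cX_\cD.$ The remaining ones are the generic points of the fibers of $X$ over $D.$ With rational coefficients, the vanishing of the tame symbol at such a point can be checked over $\Qb.$ There it is the restriction of $z_x\cdot b_x$ to the function field of $X_x.$ This is zero because the divisor class $z_x$ restricts to zero.

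Suppose that $\theta_F$ is the restriction of a class in $H^4(X,4).$ The two classes then agree on $X\setminus Z$ for some divisor $Z\supset X_D.$ Hence the boundary of $\theta$ vanishes in $H^5_Z(X,4).$ Over $\Qb,$ this says that
\[\sum_x[z_x]\cdot b_x=0\quad\text{in }H^5_Z(X_\Qb,4),\]
where $[z_x]\in H^4_Z(X_\Qb,2)$ is the cycle class. Since $\dim X=3,$ the step $F^4$ of the Hodge filtration on the logarithmic de Rham complexes of $X$ and $X\setminus Z$ is zero. Thus the regulator on this group takes values in $H^4_Z(X(\C),\C/\R(4))\cong H^4_Z(X(\C),\R).$ Up to a common non-zero factor, it sends $[z_x]\cdot b_x$ to $r(b_x)$ times the singular cohomology class of $z_x.$ So the real cycle $\sum r(b_x)z_x$ has class zero in $H^4_Z(X(\C),\R).$ As tensoring with $\R$ is exact, it belongs to $R(X)\otimes\R.$
\end{proof}

\section{The case of a modular threefold}\label{section: modular}

The equation \eqref{eq: Tate form} has discriminant $t^6(t+1)^3(9t+1).$ Together with the point $(0,0),$ it defines the universal elliptic curve with a point of order $6$ (\cite{Kubert}). For a positive multiple $N$ of $6,$ put
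\[\cY:=\Spec\Z\Big[\frac1N,\,t,\,\frac1{t(t+1)(9t+1)}\Big].\]
Let $\cE\longrightarrow\cY$ be this elliptic curve and let $\cX:=\cE\times_\cY\cE.$ We use the notation of Subsection~\ref{subsection: criterion}. Thus $Y$ is the modular curve $Y_1(6).$ Since $(\Z/6)^\times=\{\pm1\},$ its complex points are the isomorphism classes of pairs $(E,C)$ with $C\subset E$ cyclic of order $6.$ A point $\tau$ of the upper half plane gives the pair $(\C/(\Z+\Z\tau),\langle1/6\rangle).$

\subsection{Complex multiplication cycles}\label{subsection: CM}

Let $K:=\Q(\sqrt{-19}).$ The primes $2$ and $3$ are inert in $K,$ and $\cO_K^\times=\{\pm1\}.$ Let $\cO_n$ be the order of conductor $n$ in $K$ and let $K_n$ be its ring class field. We refer to \cite{Cox} for the theory of complex multiplication. {\em From now on, $p$ denotes a prime greater than $29$ that is inert in $K.$} Put
\[\Sigma_p:=\{(E,C)\in Y(\Qb)\mid\End(E)\cong\cO_p\}.\]

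\begin{lemma}\label{lem: CM points}
The map $(E,C)\mapsto E/C$ is a bijection from $\Sigma_p$ onto the set of isomorphism classes of elliptic curves with endomorphism ring $\cO_{6p}.$ Hence $\Gal(\Qb/K)$ acts on $\Sigma_p$ through a simply transitive action of $\Gal(K_{6p}/K)\cong\Pic(\cO_{6p}).$
\end{lemma}

\begin{proof}
Write $E=\C/\Lambda$ and $E/C=\C/\Lambda'$ with $\Lambda\subset\Lambda'\subset K.$ The two lattices differ only at $\ell=2,3.$ As $\ell$ is inert, $\ell^{-1}\Lambda_\ell/\Lambda_\ell$ is a line over the field $\cO_K/\ell.$ Since $\Lambda'_\ell$ lies strictly between $\Lambda_\ell$ and $\ell^{-1}\Lambda_\ell,$ its order has conductor $\ell,$ and $\cO_K\Lambda'_\ell=\ell^{-1}\Lambda_\ell.$ Thus $\Lambda'$ has order $\cO_{6p}$ and $\Lambda=6\cO_p\Lambda'.$ The last formula defines the inverse map.
\end{proof}

For $x=(E,C)\in\Sigma_p,$ let $\alpha$ be the endomorphism of $E$ that acts on the tangent space by $p\sqrt{-19}.$ Let
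\[z_x:=\Gamma_\alpha-\Gamma_{-\alpha}\]
be the difference of the graphs of $\alpha$ and $-\alpha.$ It is a divisor on $X_x=E\times E,$ and hence a cycle of codimension two on $X_\Qb.$ For $\sigma\in\Gal(\Qb/\Q),$ we have $\sigma z_x=z_{\sigma x}$ if $\sigma$ fixes $K,$ and $\sigma z_x=-z_{\sigma x}$ otherwise.

The next proposition is the form of Schoen's theorem that we need. The method of proof, which plays a small period against a uniform bound on torsion, is his (\cite{Schoen}; see also \cite{BDLP}).

\begin{prop}\label{prop: Schoen}
For all sufficiently large $p,$ there are $x\in\Sigma_p$ and $\sigma\in\Gal(K_{6p}/K_6)$ such that $z_{\sigma x}-z_x\notin R(X).$
\end{prop}

The space of cusp forms of weight $4$ on $\Gamma_1(6)$ is spanned by the newform
\[f(w)=\big(\eta(w)\eta(2w)\eta(3w)\eta(6w)\big)^2=e^{2\pi iw}+\cdots.\]
Let $\zeta_1,\zeta_2$ be the standard coordinates on $(\C/(\Z+\Z w))^2.$ The form $\omega:=f(w)\,dw\wedge d\zeta_1\wedge d\zeta_2$ descends to $X(\C).$ It is square integrable, so it extends to any smooth compactification. Let $M$ and $\per$ be as in Subsection~\ref{subsection: divisor}.

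\begin{lemma}\label{lem: M}
The subgroup $\per(M)\subset\C$ is discrete. There is an integer $m\geq1$ that kills the $\Gal(\Qb/K_{6p})$-invariants of $M\otimes\Q/\Z$ for all $p.$
\end{lemma}

\begin{proof}
Let $\mathbb V$ be the local system on $Y(\C)$ formed by the first rational cohomology of the fibers of $\cE.$ Since $Y$ is affine and $\mathbb V$ has no invariants, the Leray spectral sequence gives
\begin{equation}\label{eq: Leray}
H^3(X(\C),\Q)=H^1(Y(\C),\Sym^2\mathbb V)\oplus H^1(Y(\C),\Q(-1))^{\oplus3}.
\end{equation}
The second summand is spanned by products with divisor classes, so it maps to zero in $\mathcal H.$

By duality, the first summand is the space of rational modular symbols of weight $4,$ and $\per$ is integration against $f.$ This space is the direct sum of the cuspidal symbols and a subspace on which the Hecke operators $T_q$ ($q\nmid6$) act by $1+q^3.$ As in the Manin-Drinfeld theorem, integration against $f$ kills the latter subspace. By the Eichler-Shimura isomorphism, it maps the real span of the cuspidal symbols isomorphically onto $\C$ (see \cite{Shokurov}). Hence the finitely generated group $\per(M)$ is discrete.

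The $l$-adic realization of the first summand of \eqref{eq: Leray} is an extension of a sum of copies of $\Q_l(-3),$ coming from the cusps, by the representation attached to $f$ (\cite{Deligne}). So, for a prime $q\nmid6l,$ the characteristic polynomial of the geometric Frobenius $\phi_q$ has integer coefficients and is independent of $l.$ Its roots have absolute value $q^3$ or $q^{3/2}$ (\cite{Weil I}). After the twist by $\Q_l(2),$ none of them has absolute value $1.$ Therefore there is a polynomial $\Phi_q\in\Z[T],$ independent of $l\neq q,$ with $\Phi_q(1)\neq0$ and $\Phi_q(\phi_q^2)=0$ on $M\otimes\Z_l.$

The primes $q=13$ and $q=29$ are inert in $K.$ The ideal $q\cO_K$ is generated by a rational integer prime to $6p,$ so it splits completely in $K_{6p}.$ Thus $\phi_q^2\in\Gal(\Qb/K_{6p}),$ and $\Phi_q(1)$ kills the invariants of $M\otimes\Q_l/\Z_l$ for $l\neq q.$ We may take $m=|\Phi_{13}(1)\Phi_{29}(1)|.$
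\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: Schoen}]
Suppose that $\tau$ represents a point $x\in\Sigma_p,$ and put $y=\Im\tau.$ Write $\alpha=a+b\tau$ and $\alpha\tau=c+d\tau$ with $a,b,c,d\in\Z.$ Then $b=p\sqrt{19}/y.$ Transport $z_x$ along the vertical ray from $\tau$ to $i\infty,$ using the real coordinates $u,v$ given by $\zeta=u+vw.$ This yields a locally finite $3$-chain on $X(\C)$ which, suitably oriented, has boundary $z_x.$ Let $\delta_\tau\in H^3((X\setminus|z_x|)(\C),\Z(2))$ be its class.

Over a point $w$ of the ray, the transport of $\Gamma_\alpha$ is given by $\zeta_1=u+vw$ and $\zeta_2=u(a+bw)+v(c+dw).$ The integral of $d\zeta_1\wedge d\zeta_2$ over it is
\[c+dw-w(a+bw)=-b(w-\tau)(w-\bar\tau).\]
For $\Gamma_{-\alpha}$ we get the opposite value. To compute $\per(\delta_\tau),$ represent $\delta_\tau$ by a subanalytic chain lying over the closed ray in a compactification of $X$ that maps to $\mathbb P^1.$ The fiber integrals depend only on homology classes, so Fubini's theorem gives
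\[|\per(\delta_\tau)|=\frac{2p\sqrt{19}}{y}\,\Big|\int_0^\infty f(\tau+is)\,s(s+2y)\,ds\Big|.\]
Since $f(\tau+is)=e^{2\pi i\tau}e^{-2\pi s}(1+O(e^{-2\pi y})),$ we obtain
\begin{equation}\label{eq: asymptotic}
|\per(\delta_\tau)|=\frac{\sqrt{19}}{\pi^2}\,p\,e^{-2\pi y}\,(1+O(y^{-1}))\qquad(y\to\infty).
\end{equation}

Now let $\tau_1=(1+\sqrt{-19})/2$ and $\tau_2=\tau_1/(6\tau_1+1).$ They are equivalent under $\Gamma_1(6),$ and $\Im\tau_2<\Im\tau_1.$ The lattice $\Z+\Z\tau_i$ has order $\cO_K.$ As $p$ is inert, its sublattice $\Z+\Z p\tau_i$ of index $p$ has order $\cO_p.$ So $p\tau_i$ represents a point $x_i\in\Sigma_p.$ In Lemma~\ref{lem: CM points}, $x_i$ corresponds to the lattice $\Lambda_i'=\frac16\Z+\Z p\tau_i,$ and $\cO_6\Lambda_i'=\frac16\Z+\Z\tau_i.$ The two lattices $\cO_6\Lambda_i'$ are homothetic. Hence the classes of $\Lambda_1'$ and $\Lambda_2'$ differ by an element of the kernel of $\Pic(\cO_{6p})\longrightarrow\Pic(\cO_6).$ In other words, $x_2=\sigma x_1$ for some $\sigma\in\Gal(K_{6p}/K_6).$

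If $z_{x_2}-z_{x_1}\in R(X),$ then Lemmas~\ref{lem: denominators} and \ref{lem: M} show that $\per(\delta_{p\tau_2})-\per(\delta_{p\tau_1})$ lies in the discrete group $m^{-1}\per(M),$ which does not depend on $p.$ By \eqref{eq: asymptotic}, this number is non-zero for large $p$ and tends to zero. So it cannot lie in that group when $p$ is large.
\end{proof}

\subsection{Relation with Eisenstein series}\label{subsection: Eisenstein}

For a lattice $\Lambda\subset\C$ of covolume $A(\Lambda),$ put
\[\bE(\Lambda):=A(\Lambda)^2\sum_{0\neq\lambda\in\Lambda}|\lambda|^{-4}.\]
It depends only on the isomorphism class of $\C/\Lambda.$ We quote the following case of the construction of the Eisenstein symbol and the computation of its regulator.

\begin{thm}[\cite{Beilinson modular}; see also \cite{Deninger} and {\cite[Section 4]{Deninger-Scholl}}]\label{thm: Eisenstein}
Let $\cE(3)$ be the universal elliptic curve over the modular curve $Y(3)$ over $\Q,$ and let $\psi$ be a rational divisor of degree zero supported on its $3$-torsion sections. There is a class $\mathrm{Eis}(\psi)\in H^3(\cE(3)\times_{Y(3)}\cE(3),3)$ with the following property. On a complex fiber $(\C/\Lambda)^2,$ its regulator in $H^2((\C/\Lambda)^2,\C/\R(3))\cong H^2((\C/\Lambda)^2,\R)$ has $(1,1)$-component
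\[\kappa\,A(\Lambda)\sum_{0\neq\lambda\in\Lambda}\frac{\widehat\psi(\lambda)}{|\lambda|^4}\,\big(d\zeta_1\wedge d\bar\zeta_2+d\bar\zeta_1\wedge d\zeta_2\big).\]
Here $\kappa\neq0$ is a universal constant, and $\widehat\psi$ is the Fourier transform of $\psi$ for the Pontryagin duality between $\C/\Lambda$ and $\Lambda$ given by the intersection form.
\end{thm}

Take $\psi=9[0]-\sum_{3P=0}[P].$ Then $\widehat\psi(\lambda)$ is $0$ for $\lambda\in3\Lambda$ and $9$ otherwise. So the sum in the theorem equals $9(1-3^{-4})\sum|\lambda|^{-4},$ whatever the level structure is.

Let $\cE'$ be the quotient of $\cE_\Q$ by its given subgroup of order $6.$ We pull $\mathrm{Eis}(\psi)$ back to the square of $\cE'$ over the finite \'etale cover of $Y$ that classifies the bases of $\cE'[3].$ We then take the trace down to $\cE'\times_Y\cE'$ and pull it back by the isogeny $X\longrightarrow\cE'\times_Y\cE'.$ The resulting class in $H^3(X,3)$ extends to a class
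\[\xi\in H^3(\cX,3)\]
if $N$ is sufficiently divisible. {\em We fix such $N$ and $\xi.$} For $x\in\Sigma_p,$ let
\[\beta_x\in H^1(\Qb,2)\]
be the pushforward of $z_x\cdot\xi|_{X_x}\in H^5(X_x,4)$ to $\Spec\Qb.$

\begin{prop}\label{prop: invertible}
Let $x\in\Sigma_p$ and $G=\Gal(K_{6p}/K).$ Then $\sum_{\sigma\in G}r(\beta_{\sigma x})\,\sigma$ is invertible in the group ring $\R[G].$
\end{prop}

\begin{proof}
Write $x=(E,C),$ $E=\C/\Lambda$ and $E/C=\C/\Lambda'$ with $\Lambda\subset\Lambda'.$ Up to a universal factor, $r(\beta_x)$ is the integral over $z_x$ of the regulator of $\xi|_{X_x}.$ Only the $(1,1)$-component contributes, and
\[\int_{z_x}\big(d\zeta_1\wedge d\bar\zeta_2+d\bar\zeta_1\wedge d\zeta_2\big)=2(\bar\alpha-\alpha)\int_Ed\zeta\wedge d\bar\zeta=-8p\sqrt{19}\,A(\Lambda).\]
As $A(\Lambda)=6A(\Lambda'),$ Theorem~\ref{thm: Eisenstein} gives $r(\beta_x)=\kappa'p\,\bE(\Lambda')$ with a constant $\kappa'\neq0$ independent of $x.$

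Put $\cO=\cO_{6p}.$ By Lemma~\ref{lem: CM points}, it suffices to show that $\sum_{[\mathfrak a]}\chi(\mathfrak a)^{-1}\bE(\mathfrak a)\neq0$ for every character $\chi$ of $\Pic(\cO).$ The substitution $\mathfrak b=\lambda\mathfrak a^{-1}$ gives
\[\sum_{[\mathfrak a]\in\Pic(\cO)}\chi(\mathfrak a)^{-1}\bE(\mathfrak a)=2A(\cO)^2\sum_{\mathfrak b}\chi(\mathfrak b)\,[\cO:\mathfrak b]^{-2},\]
where $\mathfrak b$ runs over the invertible ideals contained in $\cO.$ The last sum is an absolutely convergent product over the prime numbers $\ell,$ so we only have to see that no factor vanishes.

For $\ell\nmid6p,$ the factor is $\prod_{\mathfrak l\mid\ell}(1-\chi(\mathfrak l)[\cO:\mathfrak l]^{-2})^{-1}.$ Let $\ell\mid6p.$ Then $\ell$ is inert. The non-zero proper principal ideals of $\cO\otimes\Z_\ell$ are generated by the elements $\ell^ju$ with $j\geq1$ and $u\in(\cO_K\otimes\Z_\ell)^\times.$ For each $j$ there are $\ell+1$ such ideals, and they have index $\ell^{2j}.$ Hence the factor differs from $1$ by at most $(\ell+1)/(\ell^4-1)<1.$
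\end{proof}

\subsection{Relations in level one}\label{subsection: relations}

Let $B:=\Spec\Z[1/N][a_1,a_2,a_3,a_4,a_6,\Delta^{-1}]$ be the space of smooth Weierstrass equations
\[y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6.\]
Let $W$ be the fourth fiber power of the universal curve over $B.$ The following lemma is a variant of a simple case of Belorousski's computation of the Chow rings of the moduli spaces $\mathcal M_{1,n}$ (\cite{Belorousski}).

\begin{lemma}\label{lem: finite dimensional}
The space $CH^3(W)_\Q$ is finite dimensional.
\end{lemma}

\begin{proof}
Stratify $W$ according to the coincidences among the origin and the four points. Each stratum is isomorphic, for some $k\leq4,$ to the scheme $U_k$ of smooth Weierstrass equations together with $k$ distinct affine points $(x_i,y_i)$ on the curve. It is enough to show that $CH^j(U_k)=0$ for $j>0.$

Let $V_k\subset\A^{2k}_{\Z[1/N]}$ be the open subscheme where the $k$ vectors $(1,x_i,x_i^2,y_i,x_iy_i)$ are linearly independent. The Weierstrass equations satisfied by the $k$ points, smooth or not, form an affine bundle over $V_k.$ On an elliptic curve with origin $O,$ the functions $1,x,x^2,y,xy$ are a basis of the sections of $\cO(5O).$ By the Riemann-Roch theorem, at most four distinct points impose independent conditions on these sections. Hence $U_k$ is an open subscheme of the affine bundle. Pullback along an affine bundle and restriction to an open subscheme are surjective on Chow groups. As $\Pic(\Z[1/N])=0,$ the claim follows.
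\end{proof}

Let $H_p\in\Z[T]$ be the monic polynomial whose roots are the $j$-invariants of the elliptic curves with endomorphism ring $\cO_p.$ Let $B_p\subset B$ and $\cD_p\subset\cY$ be defined by $H_p(j)=0.$ The function $j$ is non-constant on every fiber of $\cY$ over $\Z[1/N],$ because it has a pole at $t=0.$ So $\cD_p$ is the closure of its generic fiber, whose set of geometric points is $\Sigma_p.$ For a finite set $S$ of primes $p,$ put $B_S=\bigcup_{p\in S}B_p$ and $\cD_S=\bigcup_{p\in S}\cD_p.$

The roots of $H_p$ are different from $0$ and $1728.$ Hence $B_{p,\Qb}$ is smooth, and the universal curve over it is \'etale locally constant with automorphism group $\{\pm1\}.$ The endomorphism $\alpha$ is therefore defined over $B_{p,\Qb}.$ Consider the fiber product
\[(\Gamma_\alpha-\Gamma_{-\alpha})\times_{B_{p,\Qb}}(\Gamma_\alpha-\Gamma_{-\alpha}).\]
It is a cycle of codimension three on $W_\Qb.$ It does not change when $\alpha$ is replaced with $-\alpha,$ so it is defined over $\Q.$ Let $Z_p$ be its closure in $W.$

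\begin{prop}\label{prop: construction}
Let $S$ be a finite set of primes $p$ and suppose that $\sum_{p\in S}c_pZ_p=0$ in $CH^3(W)_\Q.$ Then there is a class $\theta\in H^4(\cX\setminus\cX_{\cD_S},4)$ whose residue at $x\in\Sigma_p$ is $c_p\,z_x\cdot\beta_x$ for every $p\in S.$
\end{prop}

\begin{proof}
By the localization sequence, the class of $\sum c_pZ_p$ in $H^6_{W_{B_S}}(W,3)$ is the boundary of a class in $H^5(W\setminus W_{B_S},3).$ The equation \eqref{eq: Tate form} defines a morphism $\cY\longrightarrow B,$ under which $W$ pulls back to $\cX\times_\cY\cX$ and $B_S$ to $\cD_S.$ We obtain a class
\[\varepsilon\in H^5\big((\cX\times_\cY\cX)|_{\cY\setminus\cD_S},3\big).\]
The map $j\colon Y\longrightarrow\A^1_\Q$ is \'etale away from $0$ and $1728,$ so $Y\longrightarrow B_\Q$ is transversal to $B_{S,\Q}.$ Hence the residue of $\varepsilon$ at $x\in\Sigma_p$ is $c_p\,z_x\times z_x\in CH^2(X_x\times X_x)_\Q.$

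Let $\pi_1,\pi_2\colon\cX\times_\cY\cX\longrightarrow\cX$ be the projections. They are smooth and projective of relative dimension two. Put
\[\theta:=\pi_{1*}(\varepsilon\cdot\pi_2^*\xi)\in H^4(\cX\setminus\cX_{\cD_S},4).\]
Residues commute with projective pushforward and with multiplication by the class $\pi_2^*\xi,$ which is defined everywhere. So the residue of $\theta$ at $x$ is
\[c_p\,\pi_{1*}\big(\pi_1^*z_x\cdot\pi_2^*(z_x\cdot\xi|_{X_x})\big)=c_p\,z_x\cdot\beta_x\]
by the projection formula and base change.
\end{proof}

\subsection{The rank of the tame kernel}

\begin{thm}\label{thm: main}
The cokernel of $H^4(\cX,4)\longrightarrow T_4(\cX)_\Q$ is infinite dimensional. In particular, $T_4(\cX)$ has infinite rank.
\end{thm}

\begin{proof}
Let $\mathcal P$ be the infinite set of primes $p$ for which the conclusion of Proposition~\ref{prop: Schoen} holds. Let $\mathcal V$ be the space of finitely supported families $c=(c_p)_{p\in\mathcal P}$ of rational numbers with $\sum c_pZ_p=0$ in $CH^3(W)_\Q.$ By Lemma~\ref{lem: finite dimensional}, $\mathcal V$ is infinite dimensional.

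Apply Proposition~\ref{prop: construction} to the members of a basis of $\mathcal V$ and extend linearly. For each $c\in\mathcal V,$ we obtain a class $\theta(c)$ on $\cX\setminus\cX_{\cD_S},$ for some finite set $S\subset\mathcal P$ containing the support of $c,$ with residues $c_p\,z_x\cdot\beta_x.$ By Proposition~\ref{prop: criterion}, this defines a linear map
\[\mathcal V\longrightarrow T_4(\cX)_\Q,\qquad c\mapsto\theta(c)_F.\]
We claim that $\theta(c)_F$ is not in the image of $H^4(\cX,4)$ unless $c=0.$

Suppose that it is in the image and that $c_p\neq0$ for some $p.$ By Proposition~\ref{prop: criterion}, the real cycle
\[e:=\sum_{p'\in S}c_{p'}\sum_{x'\in\Sigma_{p'}}r(\beta_{x'})\,z_{x'}\]
belongs to $R(X)\otimes\R.$ The group $\Gal(\Qb/K)$ acts $\R$-linearly on real cycles and preserves $R(X)\otimes\R.$

Choose $x\in\Sigma_p$ and $\sigma\in\Gal(K_{6p}/K_6)$ as in Proposition~\ref{prop: Schoen}. The extension $K_{6p}/K_6$ is totally ramified above $p,$ whereas $K_{6p'}/K$ is unramified above $p$ for $p'\neq p.$ So $\sigma$ lifts to an element $\tilde\sigma$ of an inertia group at $p$ in $\Gal(\Qb/K),$ and $\tilde\sigma$ acts trivially on $\Sigma_{p'}$ for all $p'\neq p.$ Let $u\in\R[\Gal(K_{6p}/K)]$ be the invertible element attached to $x$ in Proposition~\ref{prop: invertible}. By Lemma~\ref{lem: CM points}, the term of $e$ indexed by $p$ is $c_p\,u\,z_x.$ As $\Gal(K_{6p}/K)$ is abelian, we get
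\[\tilde\sigma e-e=c_p\,u\,(z_{\sigma x}-z_x)\in R(X)\otimes\R.\]
Applying $c_p^{-1}u^{-1},$ we find that the rational cycle $z_{\sigma x}-z_x$ belongs to $R(X)\otimes\R,$ and hence to $R(X).$ This contradicts the choice of $x$ and $\sigma.$
\end{proof}

\begin{rem}
By the proof of Proposition~\ref{prop: low degree}, the theorem says that the differential $d_2\colon E_2^{0,4}\longrightarrow E_2^{2,3}$ in the coniveau spectral sequence of weight $4$ for $\cX$ has infinite rank. Thus both of these terms are infinite dimensional.
\end{rem}

\subsection{Other models}

Shrinking a model, for instance by enlarging $N,$ can only enlarge its tame kernels. We first show that we may also compactify.

\begin{cor}\label{cor: projective}
After enlarging $N,$ the scheme $\cX$ has a smooth projective compactification $\overline\cX$ over $\Z[1/N]$ such that $T_4(\overline\cX)$ has infinite rank.
\end{cor}

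\begin{proof}
The minimal regular model of \eqref{eq: Tate form} over $\mathbb P^1_\Q$ has singular fibers of types $I_6,I_3,I_1,I_2$ at $t=0,-1,-1/9,\infty.$ Its fiber square is singular only at the pairs of nodes, where it has ordinary double points $x_1y_1=x_2y_2.$ Blowing these up gives a smooth projective compactification $\overline X$ of $X.$ Over $\Qb,$ each exceptional quadric meets the rest of the boundary in two lines of each ruling. Hence the smooth locus of the reduced boundary $\overline X\setminus X$ becomes a disjoint union of copies of $\Gm^2$ over some number field $L.$

Enlarge $N$ so that $\overline X$ extends to a smooth projective compactification $\overline\cX$ of $\cX$ whose reduced boundary has a smooth dense open subscheme $\mathcal S$ that becomes a disjoint union of copies of $\Gm^2$ over $\cO_L[1/N].$ Let $T_3(\mathcal S)$ be the sum of the tame kernels of the components of $\mathcal S.$ It has finite rank by Lemma~\ref{lem: torus}, the theorem of Bass and Tate for $\cO_L[1/N],$ and the fact that restriction to a finite field extension has torsion kernel.

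The tame symbols on $\overline\cX$ form a complex (\cite{Kato}). So the tame symbols of an element of $T_4(\cX)$ along the boundary are unramified on $\mathcal S.$ We thus have an exact sequence
\[0\longrightarrow T_4(\overline\cX)\longrightarrow T_4(\cX)\longrightarrow T_3(\mathcal S),\]
and the corollary follows from Theorem~\ref{thm: main}.
\end{proof}

\begin{cor}\label{cor: all fields}
Let $F'$ be a finitely generated field of transcendence degree $d\geq4$ over $\Q.$ Every regular model of $F'$ has a dense open subscheme $\mathcal U$ such that $T_n(\mathcal U)$ has infinite rank for $5\leq n\leq d+1.$
\end{cor}

\begin{proof}
Write the function field of $\cX$ as $F=F_0(\vartheta)$ with $F_0=\Q(t_1,t_2,t_3),$ and let $P\in F_0[s]$ be the minimal polynomial of $\vartheta.$ For a suitable ring $A_0=\Z[t_1,t_2,t_3,1/h],$ the algebra $A_1=A_0[s]/(P)$ is finite \'etale over $A_0,$ and $\Spec A_1$ is an open subscheme of $\cX.$ In particular, $T_4(\Spec A_1)$ has infinite rank.

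The element $s-\vartheta$ is a unit of $A_1[s,1/P],$ and norms commute with tame symbols. So we have a homomorphism
\[T_4(\Spec A_1)\longrightarrow T_5(\Spec A_0[s,1/P]),\qquad\theta\mapsto N_{F(s)/F_0(s)}\big(\{s-\vartheta\}\cdot\theta\big).\]
It is injective, because the tame symbol of the image of $\theta$ at the place $P$ of $F_0(s)$ is $\pm\theta.$ By Lemma~\ref{lem: torus}, the model
\[\mathcal U_0:=\Spec A_0[s,1/P]\times\Gm^{d-4}\]
of the purely transcendental field in $d$ variables over $\Q$ has $T_n(\mathcal U_0)$ of infinite rank for $5\leq n\leq d+1.$

The field $F'$ is a finite extension of this field. Hence any regular model of $F'$ has a dense open subscheme $\mathcal U$ that is \'etale over $\mathcal U_0.$ Restriction maps $T_n(\mathcal U_0)$ into $T_n(\mathcal U)$ with torsion kernel.
\end{proof}

\end{document}
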